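\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\RA}{\mathbf{R}_A}
\newcommand{\RAr}{\mathbf{R}_A^{\mathrm{res}}}
\newcommand{\dcl}{\operatorname{dcl}}
\newcommand{\dclr}{\operatorname{dcl}^{\mathrm{res}}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\ex}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{notations}{Notations and conventions}
\numberwithin{equation}{section}

\begin{document}

\title{An O-minimal Pole on the Rationals}
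\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The ordered additive group of rational numbers is shown to have an o-minimal expansion that defines a real closed field with underlying set $\Q$. It follows that an o-minimal expansion of this group can define a bijection between a bounded and an unbounded interval, which answers an old question. The same holds for every nontrivial countable divisible archimedean ordered group.
\end{abstract}

\maketitle

\section*{Introduction}

\noindent
The ordered group $(\Q;<,+)$ is o-minimal, but all its definable functions are piecewise affine, and it is too small to be the additive group of a real closed field. Wilkie showed that it nevertheless has proper o-minimal expansions; see \cite{Mi}. How far can such an expansion be from a linear one? A natural test is whether it has a \emph{pole}: a definable unary function that maps a bounded set onto an unbounded set. Miller's note \cite{Mi}, \emph{Re-examination of an old question}, records the following as open, and reports that the answer is widely believed to be negative:
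\begin{center}
\emph{Does some o-minimal expansion of $(\Q;<,+)$ have a pole?}
\end{center}
We show that the answer is positive. First we fix some terminology.

\begin{notations}
``Definable'' allows parameters and ``$0$-definable'' does not. The $n$th iterates of $\log$ and $\exp$ are $\log_n$ and $\exp_n$, and $|u|$ is the euclidean norm of a tuple $u$. For $S\subseteq\R^{m+1}$ and $a\in\R^m$ we put $S_a:=\{y:(a,y)\in S\}$. Basic o-minimality, as in \cite{D98}, is used freely.
\end{notations}

\noindent
Here is our main result. It is proved in Section~\ref{choose}.

\begin{theorem}\label{main}
Let $G$ be a countable divisible subgroup of $(\R;+)$ with $1\in G$, for example $G=\Q$. Then there are binary operations $\boxplus$, $\boxtimes$ on $G$ such that:
\begin{enumerate}
\item[(i)] $(G;<,\boxplus,\boxtimes)$ is a real closed ordered field with zero $0$ and identity $1$;
\item[(ii)] $(G;<,+,\boxplus,\boxtimes)$ is o-minimal.
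\end{enumerate}
In particular, inversion in this field is a pole: it maps $(0,1)$ onto $(1,\infty)$.
\end{theorem}

\noindent
Every nontrivial countable divisible archimedean ordered group is isomorphic to such a $G$. Countability cannot be dropped (Proposition~\ref{uncountable}).

It helps to view the problem from the side of the field. We look for an increasing bijection $A$ of $[0,\infty)$ such that the real field expanded by
$$x\oplus y\ :=\ A^{-1}\big(A(x)+A(y)\big)$$
is o-minimal and has an elementary substructure on whose positive part $A$ takes only rational values. We take for $A$ an analytic solution of the Abel equation $A(\ex^x)=A(x)+1$. Let $\RA$ be the real field expanded by $\oplus$ and $A'$, but \emph{not} by $A$. Let $\RAr$ be its variant in which these functions are restricted to bounded sets. (Precise definitions are in Section~\ref{prelim}.) Most of the paper goes into the following.

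\begin{theorem}\label{dclthm}
The structure $\RA$ is o-minimal, and every subset of $\R$ has the same definable closure in $\RA$ as in $\RAr$.
\end{theorem}

\noindent
The second assertion is the crucial one. By a theorem of Gabrielov it implies that each definable number is pinned down by finitely many derivatives of $A$ at finitely many points and by finitely many additive relations among values of $A$. Such data survive when we move these values to nearby rationals.

\subsection*{Why Abel functions?}
Limits at infinity tend to betray $A$. If $A(x)=\log x+o(1)$, say, then $(x\oplus t)/x$ tends to $\ex^{A(t)}$ as $x\to\infty$. So $\ex^A$ is definable from $\oplus$, and the values of $A$ on any elementary substructure include $\log n$ for all large $n$. In fact, it is shown in \cite{Mi} that an o-minimal pole on $\Q$ yields an o-minimal expansion of the real field that is not exponentially bounded. Accordingly, our $x\oplus x$ outgrows every $\exp_n$. Boshernitzan \cite{Bo} placed solutions of the Abel equation in Hardy fields, Padgett \cite{Pa} ordered the germs of one-variable terms built from such a solution, and Fu \cite{Fu} obtained o-minimality under an unproved regularity assumption. The o-minimality of $\RA$ is only a tool here, but we know no published source for it and so include a proof.

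\subsection*{Related methods}
Sections~\ref{jets} and~\ref{ineq} share the use of a descending chain with the way in which Aschenbrenner, van den Dries, and van der Hoeven analyze simple extensions of asymptotic couples \cite[Proposition~4.1, Lemma~4.5]{ADH22}. Starting from a new element, they repeatedly subtract a known element and pass to the logarithmic derivative. This produces ever smaller archimedean classes, hence linearly independent values, and the outcome is unaffected by a small perturbation of the starting element. We run a descent along iterated logarithms, on a jet instead of a single value. We continue it until a given finite-dimensional subspace of the value group has been left behind, and we use its stability under perturbation to handle points that lie very close together. No result of \cite{ADH22} is quoted in the proofs.

The proofs have several debts. Balancing logarithms against the dimension of the value group is from Wilkie \cite{W96}, and the bookkeeping with differentials follows work on Ax's theorem such as \cite{Ki}. Lemma~\ref{invariant} is akin to the use of the Stirling automorphism in \cite[Chapters~12,~13]{ADH17}. Lemma~\ref{lion} is a case of a theorem of Lion \cite{Li}. Describing definable sets by iterated limits, as in Section~\ref{closure}, goes back to \cite{W99}; see also \cite{BS}. The idea of building an analytic function so that a prescribed countable set becomes an elementary substructure is due to Wilkie \cite{W98}.

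\section{Preliminaries}\label{prelim}

\subsection*{Abel functions}
By an \emph{Abel function} we mean a real analytic $A\colon\R\to\R$ with $A'>0$ everywhere, $A(0)=0$, and $A(\ex^x)=A(x)+1$ for all $x$. Kneser \cite{Kn} constructed one. \emph{Until the end of Section~\ref{closure} we fix an Abel function $A$.} It maps $[0,\infty)$ onto itself, so $\oplus$ is defined and analytic on a neighborhood of $[0,\infty)^2$. Note that $A(1)=1$ and $x\oplus1=\ex^x$. Differentiating $A(x)=A(\log x)+1$ gives
\begin{equation}\label{abel}
A^{(k)}(x)\ =\ x^{-k}\sum_{j=1}^k s_{kj}A^{(j)}(\log x)\qquad(x>0,\ k\ge1),
\end{equation}
with integers $s_{kj}$ and $s_{11}=1$.

\begin{lemma}\label{bounds}
Each $A^{(k)}$ with $k\ge1$ is bounded on $[0,\infty)$, and $x^2A'(x)$ has a positive lower bound on $[1,\infty)$.
\end{lemma}
\begin{proof}
Put $m(x):=\max_{1\le j\le k}|A^{(j)}(x)|$. By \eqref{abel} we have $m(x)\le m(\log x)$ for all large $x$. Also $x^2A'(x)=xA'(\log x)\ge(\log x)^2A'(\log x)$ for $x\ge\ex$. Iterating these inequalities reduces both claims to a compact interval.
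\end{proof}

\subsection*{Two structures}
The \emph{primitives} are the total analytic functions
$$f(s)\ :=\ A'(s^2),\qquad g(s,t)\ :=\ s^2\oplus t^2,$$
together with all their partial derivatives of all orders. Differentiating the identity $A(g)=A(s^2)+A(t^2)$ shows:
\begin{enumerate}
\item[(P)] each primitive is a polynomial over $\Z$, independent of $A$, in $s$, $t$, $g$, $1/A'(g)$, and the $A^{(k)}(s^2)$, $A^{(k)}(t^2)$, $A^{(k)}(g)$ with $k\ge1$.
\end{enumerate}
Let $\cL$ be the language of ordered rings with a symbol for each primitive, and let $\RA$ be the resulting $\cL$-structure on $\R$. Partial derivatives of terms are again given by terms. Every existential formula is equivalent to one of the form $\exists u\,F(x,u)=0$ with $F$ a term. A \emph{system} $F(t;x)$ is a tuple of terms of the same length as the tuple $x$ of unknowns. A zero of $F(t;\cdot)$ is \emph{nonsingular} if $\partial F/\partial x$ is invertible there.

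Let $\RAr$ be the real ordered field expanded by the restrictions of the primitives to the boxes $[-n,n]$, respectively $[-n,n]^2$, for $n\ge1$, extended by $0$ outside the box. The restrictions of $\oplus$ to $[0,n]^2$, of $A^{(k)}$ ($k\ge1$) to $[0,n]$, and of $\log$ to $[1/n,n]$ are $0$-definable in $\RAr$. By \cite{D86}, $\RAr$ is o-minimal and polynomially bounded with field of exponents $\Q$. We write $\dcl$ and $\dclr$ for definable closure in these two structures and their elementary extensions. We let $\rk$ be the rank function of the pregeometry $\dclr$, taken over the empty set.

Fix a $(2^{\aleph_0})^+$-saturated elementary extension $R$ of the expansion of $\R$ by \emph{all} functions and relations. Let $\cO$ be its ring of finite elements, $\st\colon\cO\to\R$ the standard part map, and $v$ the valuation given by $\cO$. Its value group is a vector space over $\Q$.

\subsection*{Three known results} We use the following.
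\begin{enumerate}
\item[(G)] (Gabrielov \cite{Ga}.) An expansion of the real ordered field by a family of restricted analytic functions that is closed under partial differentiation is model complete. In particular, each $0$-definable set of $\RAr$ is defined by an existential formula without parameters.
\item[(V)] (Wilkie's inequality \cite[Section~5]{D97}.) For each finite $X\subseteq R$,
$$\rk X\ \ge\ \rk\st(X\cap\cO)+\dim_{\Q}v\big(\dclr(X)^\times\big).$$
This is the inequality for the finitely generated model $\dclr(X)$ with its ring of finite elements. Its residue field is identified via $\st$ with an elementary substructure of $\RAr$.
\item[(C)] (Wilkie \cite[Theorem~1.9]{W99}.) Consider an expansion of the real ordered field by total $C^\infty$-functions. Suppose that for each quantifier-free definable $S\subseteq\R^n$ the number of connected components of $S\cap L$ is bounded as $L$ ranges over the affine subspaces of $\R^n$. Then the expansion is o-minimal.
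\end{enumerate}

\subsection*{Differentials}
Choose a $\dclr$-basis of $R$, and let $\Omega$ be the $R$-vector space with basis the symbols $db$, for $b$ in this basis. Each element of $R$ has the form $\phi(b)$, where $b$ is a tuple of distinct basis elements and $\phi$ is $0$-definable in $\RAr$. Such a $\phi$ is $C^1$ near $b$, and its germ at $b$ is determined by $\phi(b)$. Hence $d\phi(b):=\sum_i\partial_i\phi(b)\,db_i$ defines a derivation $d\colon R\to\Omega$. We write $\langle\,\cdot\,\rangle$ for $R$-linear span in $\Omega$. Then:
\begin{enumerate}
\item[(D1)] $d\phi(u)=\sum_i\partial_i\phi(u)\,du_i$ whenever $\phi$ is $0$-definable in $\RAr$ and $C^1$ near $u$;
\item[(D2)] $\dim\langle dX\rangle=\rk X$ for finite $X\subseteq R$.
\end{enumerate}
Here (D1) is the chain rule, and it gives $\le$ in (D2). For $\ge$, note that by Sard's theorem a $\dclr$-independent tuple is not a critical value of a $0$-definable $C^1$-map.

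\section{Flat Jets}\label{jets}

\noindent
\emph{In this section $a$ and $b$ are positive infinite elements of $R$.} Put
$$\cO_a\ :=\ \{z\in R:\ |z|\le a^n\text{ for some }n\},$$
and call $z$ \emph{negligible at $a$} if $|z|\le a^{-n}$ for all $n$. These $z$ form an ideal of $\cO_a$. Let $W(a)$ be the $\Q$-linear span of the values $v(\log_na)$, $n\ge0$. We say that $a$ and $b$ are \emph{linked} if $\log_pa-\log_qb\in\cO$ for some $p$, $q$.

\begin{lemma}\label{linked}
Being linked is an equivalence relation. Moreover:
\begin{enumerate}
\item[(i)] if $b_1,\dots,b_m$ are linked, then there are $p_1,\dots,p_m$ such that the differences of the elements $c_j:=\log_{p_j}b_j$ are negligible at each $c_j$;
\item[(ii)] if $a_1,\dots,a_s$ are pairwise unlinked, then the values $v(\log_na_i)$ lie in distinct archimedean classes, and so are $\Q$-linearly independent.
\end{enumerate}
\end{lemma}
\begin{proof}
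If $a-b\in\cO$, then $\log a-\log b\in a^{-1}\cO$ is negligible at $\log a$. This gives transitivity and (i). If $va$ and $vb$ have the same archimedean class, then $v(\log a)=v(\log b)$, so $\log_2a-\log_2b\in\cO$. As $\log_pa-\log_qa\notin\cO$ for $p\ne q$, this gives (ii).
\end{proof}

\subsection*{Jets along the logarithmic scale}
Let $M\ge1$ and $\ell_n:=\log_na$. An \emph{$M$-jet} is an element $Y=y_1h+\dots+y_Mh^M$ of $R[h]/(h^{M+1})$ with $y_1>0$. Define $M$-jets $Y_n$ by
\begin{equation}\label{push}
Y_0\ :=\ Y,\qquad Y_{n+1}(h)\ :=\ Y_n\big(\ell_n(\ex^h-1)\big).
\end{equation}
Thus if $Y$ is the Taylor expansion of $F(a+h)-F(a)$, then $Y_n$ is the corresponding expansion of $F\circ\exp_n$ at $\ell_n$. The coefficients of $Y_n$ are linear combinations of $y_1,\dots,y_M$ over $\Q[\ell_0,\dots,\ell_{n-1}]$, and
\begin{equation}\label{logy}
\log Y_n'(0)\ =\ \log y_1+\ell_1+\dots+\ell_n.
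\end{equation}
We call $Y$ \emph{flat at $a$} if for every $n$ the coefficients of $Y_n$, and also $1/Y_n'(0)$, lie in $\cO_{\ell_n}$. In that case $Y_n$ is flat at $\ell_n$.

\begin{lemma}\label{perturb}
If $Y$ is flat at $a$ and the coefficients of $\widetilde Y-Y$ are negligible at $a$, then $\widetilde Y$ is flat at $a$.
\end{lemma}
\begin{proof}
Since $\Q[\ell_0,\dots,\ell_{n-1}]\subseteq\cO_a$, the coefficients of $\widetilde Y_n-Y_n$ are negligible at $a$, and hence at $\ell_n$.
\end{proof}

\noindent
For $\phi\in h+h^2\Q[[h]]$ define an automorphism $\sigma_\phi$ of $\Q[U_1,\dots,U_{M-1}]$ by
$$\sum_{k=1}^{M-1}\sigma_\phi(U_k)h^k\ \equiv\ \sum_{k=1}^{M-1}U_k\phi^k+\log\phi'\quad\bmod h^M.$$
This describes the effect of $Y\mapsto Y\circ\phi$ on $\log Y'$, so it is an action of the group of such $\phi$ under composition. Note that $\sigma_\phi(U_k)-U_k$ is an affine function of $U_1,\dots,U_{k-1}$. Put $\sigma:=\sigma_{\log(1+h)}$. Give $U_k$ weight $k$, and call a polynomial \emph{isobaric} if all its monomials have the same weight.

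\begin{lemma}\label{invariant}
If $Q\in\Q[U_1,\dots,U_{M-1}]$ is isobaric and $\sigma Q=Q$, then $Q\in\Q$.
\end{lemma}
\begin{proof}
The $\phi$ with $\sigma_\phi Q=Q$ form a group. It is closed under $\phi\mapsto-\phi(-h)$, because $U_k\mapsto(-1)^kU_k$ sends $Q$ to $\pm Q$. So it contains $\log(1+h)=h-\frac12h^2+\cdots$ and $-\log(1-h)$, and hence their composite
$$\log\big(1-\log(1-h)\big)\ =\ h+\tfrac16h^3+\cdots.$$
For $m\ge2$, the commutator of $h+c_1h^2+\cdots$ and $h+c_2h^{m+1}+\cdots$ has the form $h\pm(m-1)c_1c_2h^{m+2}+\cdots$. Thus for every $m\ge1$ the group contains some $\phi=h+ch^{m+1}+\cdots$ with $c\ne0$. Suppose $U_m$ is the last variable that occurs in $Q$. This $\sigma_\phi$ fixes $U_1,\dots,U_{m-1}$ and sends $U_m$ to $U_m+(m+1)c$. So $Q$ is periodic in $U_m$, which is absurd.
\end{proof}

\begin{prop}\label{values}
Let $Y$ be an $M$-jet that is flat at $a$. Then the value group of the field $\Q(a,y_1,\dots,y_M,\log y_1)$ contains $M+1$ linearly independent elements of $W(a)$.
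\end{prop}
\begin{proof}
Write $\log Y_n'(h)\equiv\sum_{k<M}u_{nk}h^k\bmod h^M$. By flatness all $u_{nk}$ lie in $\cO_{\ell_n}$, and the $u_{0k}$ lie in the field under consideration. From \eqref{push} we get $Y_n(h)=Y_{n+1}\big(\log(1+h/\ell_n)\big)$, and so
\begin{equation}\label{rec}
u_{n0}=u_{n+1,0}-\ell_{n+1},\qquad u_{nk}=\ell_n^{-k}\,\sigma(U_k)(u_{n+1,1},\dots,u_{n+1,k})\quad(k\ge1).
\end{equation}
Below, $P$ is a nonzero element of $\Q[Z,U_0,\dots,U_{M-1}]$, where $Z$ has weight $-1$ and $U_0$ has weight $0$. Put $P[n]:=P(\ell_n,u_{n0},\dots,u_{n,M-1})\in\cO_{\ell_n}$. Let $T$ be the substitution
$$Z\mapsto1,\qquad U_0\mapsto U_0-Z,\qquad U_k\mapsto\sigma(U_k)\quad(k\ge1).$$
It does not increase total degree, and it is injective on the isobaric polynomials of any given weight. Let $P_w$ be the part of $P$ of weight $w$. Then \eqref{rec} gives
\begin{equation}\label{expand}
P[n]\ =\ \sum_w\ell_n^{-w}\,(TP_w)[n+1].
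\end{equation}
Let $w(P)$ be the least weight occurring in $P$, and put $P^\sharp:=TP_{w(P)}\ne0$.

\medskip\noindent
{\bf Claim}: the sequence $P,P^\sharp,P^{\sharp\sharp},\dots$ reaches an element of $\Q^\times$.

\medskip\noindent
Let $e$ be the degree of $P_{w(P)}$ in $U_0$. Then $P^\sharp=\sum_{i\le e}Q_i\cdot(U_0-Z)^i$ with $Q_i\in\Q[U_1,\dots,U_{M-1}]$ and $Q_e\ne0$. If $e>0$, then each monomial $\mathfrak mU_0^e$ of $P^\sharp$ is accompanied by the monomial $\mathfrak mZ^e$ of smaller weight. So the part of $P^\sharp$ of least weight has degree $<e$ in $U_0$. After finitely many steps we have $e=0$, and from then on the sequence stays in $\Q[U_1,\dots,U_{M-1}]$.

For $P$ in this ring and $Q:=P_{w(P)}$ we have $P^\sharp=\sigma Q=Q+(\text{terms of smaller weight})$. Thus $0\le w(P^\sharp)<w(P)$ unless $\sigma Q=Q$. In the latter case $P^\sharp=Q\in\Q^\times$ by Lemma~\ref{invariant}. This proves the claim.

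\medskip
Let $w_n(P)$ be the least weight in the $n$th term of the sequence, starting with $w_0(P)=w(P)$. By the claim, $w_n(P)=0$ for large $n$. Now $\ell_n>\cO_{\ell_{n+1}}$, so downward induction on $n$ using \eqref{expand} gives
$$P[0]\ =\ q(1+\text{infinitesimal})\prod_n\ell_n^{-w_n(P)},\qquad q\in\Q^\times.$$
In particular, $P[0]\ne0$ and $v(P[0])\in W(a)$.

It remains to count. If two such $P$ give the same value, then a nontrivial $\Q$-linear combination of them is zero or gives a larger value. Hence the $P$ of degree at most $D$ give exactly $\binom{D+M+1}{M+1}$ values. For these $P$ we have $|w_n(P)|\le MD$ for all $n$. Suppose all the values $v(P[0])$ lay in a subspace of dimension at most $M$. Then they would be determined by $M$ fixed coordinates $w_n$, so the $P$ of degree at most $D$ would give at most $(2MD+1)^M$ values. This is false for large $D$.
\end{proof}

\subsection*{Clusters} The next lemma trades short jets at several nearby points for one long jet at a single point.

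\begin{lemma}\label{hermite}
Let $C\subseteq R$ have $\mu$ elements, with $\min C=a$ and $c-a$ negligible at $a$ for all $c\in C$. Let $t_c\ge0$ be given by $a\oplus t_c=c$, and let $N\ge2$. Then each $t_c$ is finite, and
$$\dclr\big\{c,\ t_c,\ A^{(k)}(c):\ c\in C,\ 1\le k<N\big\}$$
contains the coefficients of a $(\mu N-1)$-jet that is flat at $a$.
\end{lemma}
\begin{proof}
Put $I:=[a,\max C]$ and $F(x):=A^{-1}\big(A(x)-A(a)\big)$, so $F(c)=t_c$. By Lemma~\ref{bounds}, $F$ is infinitesimal on $I$ and all its derivatives are finite on $I$. Let $Y$ be the $(\mu N-1)$-jet of $F$ at $a$. By the Abel equation, $Y_n$ is the jet at $\ell_n$ of the function $A^{-1}\big(A(x)-A(\ell_n)\big)$. So $Y_n$ has finite coefficients and $Y_n'(0)=A'(\ell_n)/A'(0)$. Thus $Y$ is flat at $a$, again by Lemma~\ref{bounds}.

Differentiating $A(F(x))=A(x)-A(a)$ expresses $F^{(k)}(c)$ rationally in the $A^{(j)}(c)$ and $A^{(j)}(t_c)$ with $1\le j\le k$. As $t_c$ is finite, $A^{(j)}(t_c)\in\dclr(t_c)$. Hence the displayed field contains the $F^{(k)}(c)$ for $c\in C$ and $0\le k<N$. It therefore contains the coefficients of the polynomial $H$ of degree $<\mu N$ with $H^{(k)}(c)=F^{(k)}(c)$ for these $c$, $k$.

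By Rolle's theorem $(F-H)^{(k)}$ has a zero in $I$ for each $k<\mu N$, while $(F-H)^{(\mu N)}=F^{(\mu N)}$ is finite on $I$. By the mean value theorem, $(F-H)^{(k)}(a)$ is negligible at $a$ for $k<\mu N$. So $H(a+h)-H(a)$ is flat at $a$ by Lemma~\ref{perturb}.
\end{proof}

\section{A Valuation Inequality}\label{ineq}

\noindent
The failure of the chain rule for unrestricted functions is measured by the following elements of $\Omega$. Here $b,c\in R$ are nonnegative, and $\omega(b):=A'(b)\,db$.
\begin{align*}
\lambda(b)\ &:=\ d\log b-db/b &&(b>0),\\
\theta_k(b)\ &:=\ dA^{(k)}(b)-A^{(k+1)}(b)\,db &&(k\ge1),\\
\theta(b,c)\ &:=\ \omega(b\oplus c)-\omega(b)-\omega(c).
\end{align*}
By (D1), $\theta_k(b)=\theta(b,c)=0$ for finite $b$, $c$. Also $\lambda(bc)=\lambda(b)+\lambda(c)$, and $\lambda(b)=0$ if $vb=0$. So $\lambda(b)$ is a $\Q$-linear function of $vb$. For $b\ge1$, \eqref{abel} gives
\begin{equation}\label{shift}
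\omega(b)\equiv\omega(\log b),\qquad \theta_k(b)\equiv b^{-k}\sum_{j=1}^ks_{kj}\theta_j(\log b)\qquad\bmod R\lambda(b).
\end{equation}

A \emph{configuration} is a pair $(X,S)$, where $X\subseteq R$ is finite and $S$ is a finite list of forms of the following kinds:
\begin{itemize}
\item $\lambda(b)$ with $b,\log b\in X$;
\item $\theta_k(b)$ with $b,A^{(k)}(b)\in X$;
\item $\theta(b,c)$ with $b,c,b\oplus c\in X$.
\end{itemize}
Then $\langle S\rangle\subseteq\langle dX\rangle$, and we put
$$\delta(X,S)\ :=\ \dim\big(\langle dX\rangle/\langle S\rangle\big)\ =\ \rk X-\dim\langle S\rangle.$$
To \emph{enlarge} a configuration means to perform finitely many of the following steps:
\begin{enumerate}
\item add to $X$ an element of $\dclr X$;
\item for $b\in X$, add $\log b$ and $\lambda(b)$, or add $A^{(k)}(b)$ and $\theta_k(b)$;
\item if two of $b$, $c$, $b\oplus c$ are in $X$, add the third and $\theta(b,c)$.
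\end{enumerate}
After each step the old quotient $\langle dX\rangle/\langle S\rangle$ maps onto the new one. So enlarging does not increase $\delta$.

For finite $X\subseteq R$, let $\rho(X)$ be the dimension of the $\Q$-linear subspace of $R/\cO$ spanned by the $A(b)$ with $b\in X$ positive infinite.

\begin{theorem}\label{inequality}
For every configuration $(X,S)$ we have
$$\delta(X,S)\ \ge\ \rk\st(X\cap\cO)+\rho(X).$$
\end{theorem}
\begin{proof}
Let $r:=\rk\st(X\cap\cO)$ and $\rho:=\rho(X)$, and let $B$ be the set of positive infinite elements of $X$. Take $N\ge2$ exceeding all $k$ for which some $\theta_k(b)$ occurs in $S$. Keeping $r$, $\rho$, $B$, $N$ fixed, we enlarge $(X,S)$ until $\delta(X,S)\ge r+\rho$ is visible. At each stage $S_\lambda$ denotes the list of $\lambda$-forms in $S$.

By Lemma~\ref{linked} we can choose $c_b=\log_{p_b}b$ for $b\in B$ such that $C:=\{c_b:b\in B\}$ is a disjoint union of nonempty sets $C_1,\dots,C_s$ with two properties: the elements $a_i:=\min C_i$ are pairwise unlinked, and $c-a_i$ is negligible at $a_i$ for $c\in C_i$. Enlarge by adding, with their forms:
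\begin{itemize}
\item the $\log_jb$, for $b\in B$ and $1\le j\le p_b$;
\item the $A^{(k)}(c)$, for $c\in C$ and $1\le k<N$;
\item the finite elements $t_c$ with $a_i\oplus t_c=c$, for $c\in C_i$.
\end{itemize}
Now all arguments in the forms $\theta_k(b)$, and all $b$, $c$, $b\oplus c$ in the forms $\theta(b,c)$ of $S$, lie in $B\cup C\cup\cO$.

\medskip\noindent
{\bf Claim}: $\dim\langle S\rangle\ \le\ \dim\langle S_\lambda\rangle+|C|N-\rho$.

\medskip\noindent
We work modulo $\langle S_\lambda\rangle$. By \eqref{shift}, the forms $\theta_k(b)$ in $S$ lie in the span of the $|C|(N-1)$ forms $\theta_k(c)$ with $c\in C$ and $1\le k<N$.

Next, $A(b)\mapsto\omega(b)$ is an additive map on the nonnegative elements of $\cO$. It extends to a $\Q$-linear map $\eta\colon\cO\to\Omega$, and $\eta(1)=\omega(1)=0$. Since $A(b)=A(c_b)+p_b$, there is $C^*\subseteq C$ with $\rho$ elements such that $A(C^*)$ is a basis of the span of $A(B\cup C)$ modulo $\cO$. Extend $\eta$ linearly to $\cO+\sum_{c\in C^*}\Q A(c)$ by $\eta(A(c)):=\omega(c)$ for $c\in C^*$. For nonnegative $b\in B\cup C\cup\cO$ put $\theta_0(b):=\omega(b)-\eta(A(b))$. Then $\theta_0$ vanishes at finite points and on $C^*$. By \eqref{shift} we have $\theta_0(b)\equiv\theta_0(c_b)$ for $b\in B$. Finally, each $\theta(b,c)$ in $S$ equals $\theta_0(b\oplus c)-\theta_0(b)-\theta_0(c)$. So these forms lie in the span of the $|C|-\rho$ forms $\theta_0(c)$ with $c\in C\setminus C^*$. This proves the claim. It remains true under the enlargements below, which add only $\lambda$-forms to $S$.

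\medskip
Lemma~\ref{hermite} gives for each $i$ a jet $Y^i$ of order $|C_i|N-1$ that is flat at $a_i$ and has its coefficients in $\dclr X$. Add these coefficients to $X$, and then add the logarithm of the linear coefficient of each $Y^i$, with its form. Let $V$ be the $\Q$-linear span of the $vb$ with $\lambda(b)$ in $S$. By Lemma~\ref{linked}(ii), the space $W:=W(a_1)+\dots+W(a_s)$ has basis $\big(v(\log_ja_i)\big)_{i,j}$. Write $W=W_{<n}\oplus W_{\ge n}$ according as $j<n$ or $j\ge n$. As $V$ is finite-dimensional, we can take $n$ with $V\cap W\subseteq W_{<n}$. Put $V':=V+W_{<n}$. Then $V'\cap W=W_{<n}$, so
$$V'\cap W_{\ge n}\ =\ \{0\}.$$
Add the $\log_ja_i$ for $1\le j\le n$, with their forms. Now $\dim\langle S_\lambda\rangle\le\dim_\Q V'$, and the value group of $\dclr X$ contains $V'$.

By \eqref{push} and \eqref{logy}, $\dclr X$ also contains $\log_na_i$, the coefficients of $(Y^i)_n$, and the logarithm of its linear coefficient. So by Proposition~\ref{values} its value group contains $|C_i|N$ linearly independent elements of $W(\log_na_i)$, for each $i$. Together these are $|C|N$ linearly independent elements of $W_{\ge n}$. Hence (V) gives
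$$\rk X\ \ge\ r+\dim_\Q V'+|C|N.$$
In view of the claim this yields $\delta(X,S)\ge r+\rho$.
\end{proof}

\noindent
We shall use the theorem only through the following consequence.

\begin{cor}\label{zeros}
Let $F(t;x)$ be a system, $t$ a tuple from $R$, and $u$ a nonsingular zero of $F(t;\cdot)$ in $R$. Then for every finite $X_0\subseteq\dclr(t,u)$,
$$\rk\st(X_0\cap\cO)+\rho(X_0)\ \le\ \rk t.$$
\end{cor}
\begin{proof}
Given a term $H$ and a tuple $z$ from a configuration, there is an enlargement $(X,S)$ with $H(z)\in X$ and $dH(z)\equiv\sum_i\partial_iH(z)\,dz_i\bmod\langle S\rangle$. Indeed, the corresponding statement holds for the field operations, and for $\oplus$ and the $A^{(k)}$ by the definition of our forms. It is preserved under composition, so it holds for all terms by (P).

Start with the entries of $t$, $u$ and no forms. Apply the above to the components of $F$, and add $X_0$. The resulting quotient $\langle dX\rangle/\langle S\rangle$ is spanned by the $dt_i$ and $du_j$. Since $F(t;u)=0$ and $\partial F/\partial x$ is invertible at $(t;u)$, it is spanned by the $dt_i$ alone. So $\delta(X,S)\le\rk t$, and Theorem~\ref{inequality} applies.
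\end{proof}

\section{Finiteness}\label{finite}

\begin{lemma}\label{finitezeros}
For every system $F(t;x)$ and real tuple $t$, there are only finitely many nonsingular real zeros of $F(t;\cdot)$.
\end{lemma}
\begin{proof}
Otherwise saturation gives a nonsingular zero $u$ in $R$ with some $u_j\notin\R$. If $u_j$ is finite, append $\st u_j$ to $t$. Then $\dclr(t,u)$ contains a positive infinite element $b$. Let $X_0$ consist of $b$ and the entries of $t$. Corollary~\ref{zeros} gives $\rk t+1\le\rk t$, a contradiction.
\end{proof}

\noindent
That such finiteness is automatically uniform was discovered by Lion \cite{Li}. We include a short proof of the case we need.

\begin{lemma}\label{lion}
For every system $F(t;x)$, the number of nonsingular real zeros of $F(t;\cdot)$ is bounded independently of $t\in\R^p$.
\end{lemma}
\begin{proof}
By adding an unknown $x_0$ and the equation $x_0\det(\partial F/\partial x)=1$ we arrange that all zeros are nonsingular. Then $Z:=\{(t,x):F(t;x)=0\}$ is a closed submanifold of its ambient space, and the projection $Z\to\R^p$ is a local diffeomorphism. Let $h(z):=|z|^{2p+2}+Q(z)$, where $Q$ is a real polynomial of degree at most $2p+1$. Let $\nabla h$ be the gradient of $h|_Z$ in the local coordinates $t$. For $q\le p$ consider the equations
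\begin{equation}\label{lagrange}
h(z_j)=h(z_0)\quad(1\le j\le q),\qquad\nabla h(z_0)+\sum_{j=1}^q\mu_j\nabla h(z_j)=0,
\end{equation}
where $z_0,\dots,z_q$ are distinct points in one fiber of $Z$ and $\mu_1,\dots,\mu_q\in\R$. These are $p+q$ equations on a manifold of dimension $p+q$. The polynomials $Q$ realize arbitrary values and gradients at any $p+1$ distinct points. So by parametric transversality we can fix $Q$ such that for all $q\le p$ all solutions of \eqref{lagrange} are nonsingular. Adding the equations of $Z$ and clearing the nonvanishing Jacobian denominators turns \eqref{lagrange} into a system with real parameters. By Lemma~\ref{finitezeros} there are only finitely many solutions.

Suppose the fibers of $Z$ have unbounded size. Let $r_i$ be the infimum of $\max_jh(z_j)$ over all $i$-tuples $(z_j)$ of distinct points in one fiber. The sublevel sets of $h|_Z$ are compact, and within a compact subset of $Z$ distinct points of a fiber stay a fixed positive distance apart. So the infimum is attained, and $r_i\to\infty$. At a minimizing tuple, no motion of $t$ decreases $h$ at all those $z_j$ with $h(z_j)=r_i$. Hence $0$ is in the convex hull of the gradients $\nabla h(z_j)$ at these points. By Carath\'eodory's theorem, $0$ is a combination of at most $p+1$ of them with positive coefficients. Thus each $r_i$ equals $h(z_0)$ for some solution of \eqref{lagrange}, contradicting $r_i\to\infty$.
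\end{proof}

\begin{prop}\label{omin}
The structure $\RA$ is o-minimal.
\end{prop}
\begin{proof}
Every quantifier-free definable set is a projection of the zero set of a term with real parameters. So by (C) it suffices to bound, for a term $F(t,x)$, the number of components of $Z_t:=\{x:F(t,x)=0\}$ independently of $t$.

Let $C_1,\dots,C_m$ be distinct components of $Z_t$. They are open and closed in $Z_t$, since analytic sets are locally connected. Let $r_i$ be the minimum of $|x|^2$ on $C_i$. Take a bounded open set $O_i$ containing the points of $C_i$ where it is attained, such that the closures $\overline{O_i}$ are disjoint and $\overline{O_i}\cap Z_t\subseteq C_i$. For large real $\kappa$, the function $|x|^2+\kappa F^2$ exceeds $r_i$ on the boundary of $O_i$ and takes the value $r_i$ in $O_i$. By Sard's theorem there is a small vector $\tau$ such that $|x|^2+\kappa F^2+\tau\cdot x$ has a nondegenerate local minimum in each $O_i$. Now apply Lemma~\ref{lion} to the gradient of this function, with parameters $(t,\kappa,\tau)$.
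\end{proof}

\section{Definable Closure}\label{closure}

\noindent
In this section formulas are $\cL$-formulas. By saturation choose $\eps_1,\eps_2,\ldots\in R$ such that, with $R_n:=\dcl(\R\cup\{\eps_1,\dots,\eps_n\})$, the element $\eps_{n+1}$ is positive and smaller than all positive elements of $R_n$. Each $R_n$ is an elementary $\cL$-substructure of $R$, and $R_0=\R$. Call $z\in R$ \emph{$R_n$-infinitesimal} if $|z|$ is smaller than all positive elements of $R_n$. For a formula $\psi(x,\tau_1,\dots,\tau_k)$, let $\psi^0(x)$ be the formula
\begin{center}
``for all small enough $\tau_1>0$, \dots, for all small enough $\tau_k>0$, $\psi(x,\tau)$'',
\end{center}
with the quantifiers in this order. By o-minimality, for tuples $a$ from $R_i$,
\begin{equation}\label{scale}
R\models\psi(a,\eps_{i+1},\dots,\eps_{i+k})\quad\Longleftrightarrow\quad R\models\psi^0(a).
\end{equation}

\subsection*{Traces}
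A formula is \emph{simple} if it is a boolean combination of existential formulas without parameters. A \emph{trace} is a set
$$\{a\in\R^m:\ R\models\psi(a,\eps_1,\dots,\eps_n)\}$$
with $\psi$ simple. By \eqref{scale}, traces are $0$-definable in $\RA$. A true existential statement over $R_{n-1}$ has a witness of norm at most $1/\eps_n$. So after increasing $n$ by one, each trace has a \emph{bounded presentation}: it is given by a boolean combination of conditions
\begin{equation}\label{bounded}
\exists u\,\big(\eps_n|u|\le1\ \wedge\ F(x,\eps_1,\dots,\eps_n,u)=0\big),\qquad F\text{ a term}.
\end{equation}

\begin{lemma}\label{boundary}
Let $S\subseteq\R^{m+1}$ be a trace. Then there are $k$ and finitely many systems $H(x,\tau_1,\dots,\tau_k;\cdot)$ with the following property. For each $a\in\R^m$ and each boundary point $c$ of $S_a$, one of the systems $H(a,\eps_1,\dots,\eps_k;\cdot)$ has a nonsingular zero whose first coordinate is finite with standard part $c$.
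\end{lemma}
\begin{proof}
Take a bounded presentation of $S$, and write $\eps=(\eps_1,\dots,\eps_n)$. For fixed $a$, each of its conditions defines a closed subset of $R$ over $R_n$. Every interval around $c$ with real endpoints contains a boundary point of one of these sets, and there are only finitely many such points. So $c=\st c'$, where $c'\in R_n$ is a boundary point of one of them, say of
$$B\ =\ \big\{y:\ \exists u\,\big(\eps_n|u|\le1\wedge F(a,y,\eps,u)=0\big)\big\}.$$
As $B$ is closed, $c'\in B$, and for some positive $\eta\in R_n$ one of the intervals $(c',c'+\eta]$, $[c'-\eta,c')$ is disjoint from $B$. Assume it is the first; the other case is symmetric and gives a second system. With $w=(u,s)$, the set $B$ is the projection of the zero set of
$$\Phi(y,w)\ :=\ F(a,y,\eps,u)^2+(\eps_n^2|u|^2+s^2-1)^2.$$
Let $\tau:=(\eps_{n+2},\eps_{n+3},\dots)$ have the same length as $(y,w)$, and put
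$$\Psi(y,w)\ :=\ y-\Phi(y,w)/\eps_{n+1}+\tau\cdot(y,w).$$
The set $D:=\{(y,w):|y-c'|\le\eta,\ \Phi(y,w)\le1\}$ is closed, bounded, and definable over $R_n$. Let $\Psi$ attain its maximum on $D$ at $(z,w)$. Comparison with a zero $(c',w_0)$ of $\Phi$ gives
$$z-c'\ \ge\ \Phi(z,w)/\eps_{n+1}-\xi,\qquad\text{with $\xi$ $R_n$-infinitesimal.}$$
Thus $z\ge c'-\xi$, and $\Phi(z,w)$ is $R_n$-infinitesimal. For $0<\eta'<\eta$ in $R_n$, the function $\Phi$ has a positive lower bound from $R_n$ on the part of $D$ where $y\ge c'+\eta'$. So $z<c'+\eta'$. Hence $z-c'$ is $R_n$-infinitesimal, $\st z=c$, and $(z,w)$ is an interior point of $D$.

It follows that the gradient of $y-\Phi/\eps_{n+1}$ takes the value $-\tau$ at $(z,w)$. By Sard's theorem, the critical values of this gradient map form a set with empty interior, and this set is definable over $R_{n+1}$. It does not contain $-\tau$, whose entries are $\dcl$-independent over $R_{n+1}$. So $(z,w)$ is a nonsingular zero of the system $\eps_{n+1}\nabla\Psi$, whose terms depend only on $F$.
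\end{proof}

\begin{prop}\label{traces}
Every $0$-definable set of $\RA$ is a trace.
\end{prop}
\begin{proof}
Quantifier-free formulas define traces, and traces are closed under boolean operations. So it suffices to show that for a trace $S\subseteq\R^{m+1}$, the set $\{a:S_a\ne\emptyset\}$ is a trace. Let $S$ be given by $\psi(x,y,\eps_1,\dots,\eps_n)$. By \eqref{scale}, the set $\{(a,c):c\in\overline{S_a}\}$ is the trace given by
$$\bigvee_{j\in\{-1,0,1\}}\psi(x,y+j\eps_1,\eps_2,\dots,\eps_{n+1}).$$
So we may assume that all $S_a$ are closed. Then $S_a\ne\emptyset$ iff $S_a$ contains $0$ or has a boundary point, and it contains all its boundary points. Take a bounded presentation of $S$ in terms of $\eps=(\eps_1,\dots,\eps_n)$, and take systems $H$ as in Lemma~\ref{boundary}. Let $Z_a$ be the set of first coordinates of the nonsingular zeros of the systems
$$H(a,\eps_{n+2},\dots,\eps_{n+k+1};\cdot).$$
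By Lemma~\ref{lion}, $|Z_a|$ is bounded independently of $a$. By \eqref{scale}, the shifted tuple of $\eps_i$ has the same type over $\R$ as $(\eps_1,\dots,\eps_k)$. So each boundary point of $S_a$ is the standard part of a finite element of $Z_a$.

Let $z\in Z_a$ satisfy $\eps_1|z|<1$. Now $z$ is definable over $\R\cup\{\eps_{n+2},\dots,\eps_{n+k+1}\}$, so by \eqref{scale} the set $\{r\in R_{n+1}:z<r\}$ is definable in $R_{n+1}$ with real parameters. It contains $1/\eps_1$ but not $-1/\eps_1$, so its infimum is a real number $c$. Thus $z-c$ is $R_{n+1}$-infinitesimal.

For a term $F$ from the bounded presentation, put
$$\nu(y)\ :=\ \min\big\{|F(a,y,\eps,u)|:\ \eps_n|u|\le1\big\}.$$
This function is continuous and definable over $R_n$. Hence $\nu(c)\in R_n$ and $|\nu(z)-\nu(c)|<\eps_{n+1}$. It follows that
$$\nu(c)=0\quad\Longleftrightarrow\quad\nu(z)<\eps_{n+1}.$$
The left side is the condition \eqref{bounded} at $(a,c)$. The right side is an existential condition on $(a,z,\eps,\eps_{n+1})$. So there is a simple formula $\psi^*$, independent of $a$, such that
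$$S_a\ne\emptyset\quad\Longleftrightarrow\quad0\in S_a,\ \text{ or }\ \psi^*(a,z,\eps,\eps_{n+1})\text{ holds for some }z\in Z_a.$$

It remains to see that the last quantifier can be expressed by a simple formula. Membership in $Z_a$ is existential. So for existential $\chi$, the statement ``at least $j$ elements of $Z_a$ satisfy $\chi$'' is existential. By inclusion-exclusion, the number of $z\in Z_a$ satisfying $\psi^*$ is a fixed $\Z$-linear combination of the numbers of $z\in Z_a$ satisfying certain existential formulas. As these numbers are bounded, we are done.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dclthm}]
O-minimality is Proposition~\ref{omin}, and clearly $\dclr\subseteq\dcl$. Let $a\in\R^m$ and $c\in\dcl(a)$. By Proposition~\ref{traces} we have $\{c\}=S_a$ for a trace $S$. Lemma~\ref{boundary} gives a nonsingular zero of a system with parameters $t=(a,\eps_1,\dots,\eps_k)$ whose first coordinate $z$ has standard part $c$. Put
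$$X_0\ :=\ \{a_1,\dots,a_m,\ z,\ 1/\eps_1,\dots,1/\eps_k\}.$$
With $b=1/\eps_i$ we have $1/\eps_{i+1}>b\oplus\dots\oplus b$ for any number of summands. So the infinite elements $A(1/\eps_i)$ lie in distinct archimedean classes, and $\rho(X_0)=k$. Now Corollary~\ref{zeros} gives
$$\rk(a,c)+k\ \le\ \rk t\ \le\ \rk a+k.$$
Thus $c\in\dclr(a)$.
\end{proof}

\section{Choosing the Abel Function}\label{choose}

\noindent
Let $G$ be as in Theorem~\ref{main}, so $\Q\subseteq G$. We now let the Abel function vary. For an Abel function $A$, let $\widehat A\colon\R\to\R$ be the odd increasing bijection that agrees with $A$ on $[0,\infty)$, and put $K_A:=\widehat A^{-1}(G)$.

\begin{prop}\label{forcing}
There is an Abel function $A$ with the following property. If $\varphi(x,y)$ is a quantifier-free formula in the language of $\RAr$, $a$ is a tuple from $K_A$, and $\RAr\models\exists y\,\varphi(a,y)$, then $\RAr\models\varphi(a,u)$ for some tuple $u$ from $K_A$.
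\end{prop}
\begin{proof}
Fix an Abel function $A_0$. Let $\cP$ be the real Banach space, under the supremum norm, of the bounded holomorphic functions $p$ on the strip $|\operatorname{Im}z|<1$ that have period $1$, are real on $\R$, and vanish at $0$. The set $\cP^+$ of $p\in\cP$ with $p'>-1$ on $\R$ is open and contains $0$. For $p\in\cP^+$,
$$A_p\ :=\ A_0+p\circ A_0$$
is an Abel function.

A \emph{condition} is given by $p\in\cP^+$, a radius $r>0$ such that the closed ball of radius $r$ around $p$ lies in $\cP^+$, a number $N$, and a finite set $E\subseteq[0,\infty)$ with $A_p(E)\subseteq G$. It determines the nonempty closed set
$$D\ :=\ \big\{q\in\cP:\ \|q-p\|\le r,\ \ A_q^{(k)}=A_p^{(k)}\text{ on $E$ for }0\le k\le N\big\}.$$
Let $D^\circ$ be the part of $D$ where $\|q-p\|<r$. Enumerate the countably many pairs $(\varphi,\gamma)$, where $\varphi(x,y)$ is quantifier-free and $\gamma$ is a tuple from $G$ of the same length as $x$. Starting with any condition $D_0$, we construct conditions with $D_{n+1}\subseteq D_n^\circ$ and radii tending to $0$. Let $D_n$ have data $E$, $N$, and let $(\varphi,\gamma)$ be the $n$th pair.

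\medskip\noindent
{\em Case~1}: there is no $p\in D_n^\circ$ with $\mathbf R^{\mathrm{res}}_{A_p}\models\exists y\,\varphi\big(\widehat A_p^{-1}(\gamma),y\big)$. Then we obtain $D_{n+1}$ from $D_n$ by halving the radius.

\medskip\noindent
{\em Case~2}: $\mathbf R^{\mathrm{res}}_{A_p}\models\varphi(a,u)$, where $p\in D_n^\circ$ and $a=\widehat A_p^{-1}(\gamma)$. Evaluating $\varphi$ at $(a,u)$ involves finitely many primitives at finitely many arguments $s$ or $(s,t)$. Take a finite set $E'\supseteq E\cup\{0\}$ in $[0,\infty)$ that contains the $|a_i|$, the $|u_j|$, and the corresponding points $s^2$, $t^2$, $s^2\oplus t^2$, computed for $A_p$. Take $N'\ge N$ exceeding the orders of these primitives.

Write $G+\sum_{b\in E'}\Q A_p(b)$ as a direct sum of $G$ and $\Q\xi_1,\dots,\Q\xi_l$. Let $\pi$ be a $\Q$-linear map from this space to $G$ that is the identity on $G$ and sends each $\xi_i$ to a nearby rational number. Suppose $q\in\cP^+$ satisfies
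\begin{equation}\label{freeze}
A_q=\pi\circ A_p\ \text{ on }E',\qquad A_q^{(k)}=A_p^{(k)}\ \text{ on }E'\quad(1\le k\le N').
\end{equation}
As $\pi$ is additive, each relevant $s^2\oplus t^2$ is then the same for $A_q$ as for $A_p$. By (P) the same goes for the relevant values of primitives. By induction on subterms it follows that
\begin{equation}\label{witness}
\mathbf R^{\mathrm{res}}_{A_q}\models\varphi(a,u),\qquad\widehat A_q(a)=\gamma,\qquad u\text{ is a tuple from }K_{A_q}.
\end{equation}

To achieve \eqref{freeze}, take $q=p+e$, where $e$ is a real trigonometric polynomial of period $1$ such that for all $b\in E'$,
$$e\big(A_0(b)\big)=\pi\big(A_p(b)\big)-A_p(b),\qquad e^{(k)}\big(A_0(b)\big)=0\quad(1\le k\le N').$$
These requirements are compatible with periodicity. Indeed, if $A_0(b)-A_0(b')\in\Z$, then $A_p(b)-A_p(b')\in\Z$, and $\pi$ fixes $\Z$. They also give $e(0)=0$. By Hermite interpolation on $\R/\Z$ we can take $e$ to depend linearly on the prescribed values. So $\|e\|$ is as small as we like if the $\pi(\xi_i)$ are close enough to the $\xi_i$. Since $\pi$ fixes $A_p(E)\subseteq G$, we thus obtain $q\in D_n^\circ$ satisfying \eqref{freeze}. Let $D_{n+1}\subseteq D_n^\circ$ be a condition with center $q$, data $E'$, $N'$, and a radius at most half that of $D_n$. All its members satisfy \eqref{freeze}, and hence \eqref{witness}.

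\medskip\noindent
By completeness the $D_n$ have a common point $p$, and it lies in every $D_n^\circ$. Put $A:=A_p$. Suppose $a$ is a tuple from $K_A$ and $\RAr\models\exists y\,\varphi(a,y)$. Then we were in Case~2 when treating the pair $\big(\varphi,\widehat A(a)\big)$, and \eqref{witness} provides the required $u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $A$ as in Proposition~\ref{forcing}, and put $K:=K_A$. By (G), each element of $\dclr(K)$ is the unique solution of an existential formula of $\RAr$ with parameters in $K$. So $\dclr(K)=K$, and then $\dcl(K)=K$ by Theorem~\ref{dclthm}. A definably closed subset of an o-minimal expansion of a real closed field is an elementary substructure. Thus $K$ is a real closed subfield of $\R$, and the $\cL$-structure on $K$ is o-minimal.

The relation $\widehat A(x)+\widehat A(y)=\widehat A(z)$ is $0$-definable in $\RA$ from $\oplus$, by distinguishing signs. So its restriction to $K$ is definable in $K$. Now $\widehat A$ restricts to an order isomorphism $K\to G$ that fixes $0$ and $1$ and turns this relation into the graph of $+$. Let $\boxplus$ and $\boxtimes$ be the images of the field operations of $K$. Then $(G;<,+,\boxplus,\boxtimes)$ is isomorphic to a structure on $K$ whose relations are definable in $K$, and so it is o-minimal.
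\end{proof}

\section{Final Remarks}

\noindent
The proof gives somewhat more than stated. Transporting all of $\RA$ along $\widehat A$ shows that $(G;<,+,\boxplus,\boxtimes)$ is an elementary substructure of an expansion of $(\R;<,+)$. Moreover, on nonnegative elements the translation $x\mapsto x+1$ is the exponential function of the field $(G;\boxplus,\boxtimes)$.

A routine diagonal argument shows that some restriction on $G$ is needed. We use a theorem of Laskowski and Steinhorn \cite{LS}: every o-minimal expansion of a nontrivial archimedean ordered group embeds elementarily into an o-minimal expansion of $(\R;<,+)$.

\begin{prop}\label{uncountable}
There is a divisible subgroup $G$ of $\R$ with $1\in G$ such that no o-minimal expansion of $(G;<,+)$ has a pole.
\end{prop}
\begin{proof}
Call a continuous real function on an open interval \emph{curved} if it agrees with each affine function at only finitely many points. Enumerate the curved functions as $(\phi_\alpha)_{\alpha<2^{\aleph_0}}$. We choose $x_\alpha$ in the domain of $\phi_\alpha$ by recursion. Let $G_\alpha$ be the $\Q$-linear span of $1$ and the $x_\beta$ with $\beta<\alpha$. We require that $x_\alpha$ lies outside the span of $G_\alpha\cup\{\phi_\beta(x_\beta):\beta<\alpha\}$ and that $\phi_\alpha(x_\alpha)\notin G_\alpha+\Q x_\alpha$. This excludes fewer than $2^{\aleph_0}$ points. The union $G$ of the $G_\alpha$ contains every $x_\alpha$ and no $\phi_\alpha(x_\alpha)$.

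By \cite{LS} and rescaling, an o-minimal expansion of $(G;<,+)$ is an elementary substructure of an expansion of $(\R;<,+)$. A pole is not piecewise affine, so by o-minimality its extension to $\R$ restricts to some $\phi_\alpha$. This gives $\phi_\alpha(x_\alpha)\in G$, a contradiction.
\end{proof}

\noindent
The Abel function in Section~\ref{choose} comes from a diagonal construction, and we have no explicit formula for an o-minimal pole on $\Q$. We also do not know whether such a pole can be a computable function on the rationals.

\begin{thebibliography}{99}

\bibitem{ADH17} M. Aschenbrenner, L. van den Dries, J. van der Hoeven, \emph{Asymptotic Differential Algebra and Model Theory of Transseries}, Ann. of Math. Stud., vol.~195, Princeton University Press, 2017.

\bibitem{ADH22} M. Aschenbrenner, L. van den Dries, J. van der Hoeven, \emph{Revisiting closed asymptotic couples}, arXiv:2110.02107.

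\bibitem{BS} A. Berarducci, T. Servi, \emph{An effective version of Wilkie's theorem of the complement and some effective o-minimality results}, Ann. Pure Appl. Logic \textbf{125} (2004), 43--74.

\bibitem{Bo} M. Boshernitzan, \emph{Hardy fields and existence of transexponential functions}, Aequationes Math. \textbf{30} (1986), 258--280.

\bibitem{D86} L. van den Dries, \emph{A generalization of the Tarski--Seidenberg theorem, and some nondefinability results}, Bull. Amer. Math. Soc. \textbf{15} (1986), 189--193.

\bibitem{D97} L. van den Dries, \emph{$T$-convexity and tame extensions II}, J. Symbolic Logic \textbf{62} (1997), 14--34.

\bibitem{D98} L. van den Dries, \emph{Tame Topology and O-minimal Structures}, Cambridge University Press, 1998.

\bibitem{Fu} Y. Fu, \emph{Towards trans-exponential o-minimal expansion of $(\R,+,\cdot,0,1,<)$}, arXiv:2604.03477.

\bibitem{Ga} A. Gabrielov, \emph{Complements of subanalytic sets and existential formulas for analytic functions}, Invent. Math. \textbf{125} (1996), 1--12.

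\bibitem{Ki} J. Kirby, \emph{Exponential algebraicity in exponential fields}, Bull. London Math. Soc. \textbf{42} (2010), 879--890.

\bibitem{Kn} H. Kneser, \emph{Reelle analytische L\"osungen der Gleichung $\varphi(\varphi(x))=\ex^x$ und verwandter Funktionalgleichungen}, J. Reine Angew. Math. \textbf{187} (1950), 56--67.

\bibitem{LS} M. C. Laskowski, C. Steinhorn, \emph{On o-minimal expansions of archimedean ordered groups}, J. Symbolic Logic \textbf{60} (1995), 817--831.

\bibitem{Li} J.-M. Lion, \emph{Finitude simple et structures o-minimales}, J. Symbolic Logic \textbf{67} (2002), 1616--1622.

\bibitem{Mi} C. Miller, \emph{Re-examination of an old question}, informal note, version of February 7, 2023, \texttt{www.asc.ohio-state.edu/miller.1987/qpole.pdf}.

\bibitem{Pa} A. Padgett, \emph{Sublogarithmic-transexponential series}, arXiv:2211.06736.

\bibitem{W96} A. J. Wilkie, \emph{Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function}, J. Amer. Math. Soc. \textbf{9} (1996), 1051--1094.

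\bibitem{W98} A. J. Wilkie, \emph{An algebraically conservative, transcendental function}, preprint, Universit\'e Paris~VII, 1998.

\bibitem{W99} A. J. Wilkie, \emph{A theorem of the complement and some new o-minimal structures}, Selecta Math. (N.S.) \textbf{5} (1999), 397--421.

\end{thebibliography}

\end{document}
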